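\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\vc}{\mathbf c}
\DeclareMathOperator{\tv}{tv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{Explicit Embeddings of $\ell_2$ into $\ell_1$ with Polylogarithmic Redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study deterministic constructions of subspaces on which the $\ell_1$ and $\ell_2$ norms are nearly proportional. For every fixed $\varepsilon\in(0,1/2)$, we construct in polynomial time an embedding of $\ell_2^N$ into $\ell_1^{N'}$ with distortion $1+\varepsilon$ and $N'=N(\log N)^{O(\log(1/\varepsilon))}$. For every fixed $\gamma>0$, we also obtain constant distortion with $N'\le N(\log N)^\gamma$. Both results improve Indyk's bound $N\exp(O((\log\log N)^2))$. They follow from new explicit uncertainty relations. The construction has $O(\log\log N)$ stages, each with a constant probability of error, and the main step is to show that these errors do not accumulate.
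\end{abstract}

\section{Introduction}

The goal of the Euclidean section problem is to find a subspace $X\subset\R^{N'}$ of large dimension $N$ such that
\begin{equation}\label{ratio}
\inf_{0\ne\y\in X}\frac{\|\y\|_1}{\|\y\|_2}\ge c\sqrt{N'},
\end{equation}
with $c$ independent of the dimension. The almost isometric version asks for a linear map $\Phi:\R^N\to\R^{N'}$ with $\|\x\|_2\le\|\Phi\x\|_1\le(1+\varepsilon)\|\x\|_2$. We call $N'/N$ the \emph{redundancy}.

Xu, Narayan, Tran and Webster \cite{XNTW} base their analysis of sparse recovery on the ratio in \eqref{ratio}. They show that a lower bound for it on a null space guarantees recovery by $\ell_1/\ell_2$ minimization, with no appeal to restricted isometries, and they verify the bound for sub-gaussian matrices. We also work directly with this ratio, by sorting coordinates according to magnitude. Our question, which they do not consider, is how to obtain the bound without randomness.

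\begin{Def}[Explicit construction]
A family of matrices is \emph{explicit} if a deterministic algorithm computes it in time polynomial in $N$, the accuracy parameters being fixed.
\end{Def}

Random subspaces solve both versions with constant redundancy \cite{FLM,Kas}. The problem of finding explicit ones is raised in \cite{JS,Mil,Sz}. A fourth moment argument going back to Rudin \cite{Rud,LLR} gives constant distortion with $N'=O(N^2)$. Indyk \cite{Ind} combined uncertainty principles with extractors and reached distortion $1+o(1)$ with redundancy
\begin{equation}\label{indyk}
\exp\big(O((\log\log N)^2)\big)=(\log N)^{O(\log\log N)}.
\end{equation}
This is the best published bound that we know, even when any constant distortion is allowed. Guruswami, Lee and Razborov \cite{GLR} obtained constant redundancy with distortion $(\log N)^{O(\log\log\log N)}$. Both parameters can be constant if $N^\delta$ random bits are available \cite{GLW,IS}. Fawzi, Hayden and Sen \cite{FHS} turned Indyk's method into explicit uncertainty relations for quantum measurements.

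We make two improvements to \eqref{indyk}. For distortion $1+\varepsilon$ we reduce the redundancy to $(\log N)^{O(\log(1/\varepsilon))}$. For \eqref{ratio} we reduce it to $(\log N)^\gamma$, where $\gamma>0$ is arbitrary and $c=c(\gamma)$. Thus the explicit problem is solved up to a polylogarithmic factor in the first case, and up to an arbitrarily small power of the logarithm in the second. We do not obtain constant redundancy.

The difficulty is the following. A vector is flattened in $\ell\asymp\log\log N$ stages. Each stage chooses among several orthogonal maps, and the numbers of choices multiply to give the redundancy. We can therefore afford only a constant number of choices per stage. Each stage then fails with constant probability, and adding the $\ell$ errors gives nothing. We design the stages so that one success is enough: a part of the vector that is treated successfully at one stage ends up flat \emph{for all later choices}. It can then be removed from the analysis, and Pythagoras' theorem bounds the total error by the error of a single stage.

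Section \ref{s:tools} reviews the earlier tools that we need. Section \ref{s:main} states the main theorem and derives the embeddings. Section \ref{s:iso} describes what success at a stage means, and Section \ref{s:flat} shows that one success implies flatness. Section \ref{s:err} bounds the total error and completes the proof. Section \ref{s:end} lists what remains open.

\section{A pseudorandomness perspective on Euclidean sections}\label{s:tools}

Logarithms are to base $2$. We take $N=2^n$ and regard vectors as functions on $\Omega=\F_2^n$. Throughout, $n$ is sufficiently large in terms of the fixed parameters, and all $o(1)$ terms are uniform over the vectors considered. Distances are Euclidean. Put
\[
\mathcal Q(g)=\{\x:\|\x\|_\infty^2\le 2^g/N\}.
\]
The point of $\mathcal Q(g)$ nearest to $\x$ is obtained by clipping coordinates, so its norm is at most $\|\x\|_2$.

For a set $I\subset[n]$ of bit positions, an \emph{$I$-fiber} is a coset of $\F_2^I$. The normalized Walsh--Hadamard transform on every $I$-fiber is denoted by $H_I$. It increases $\|\cdot\|_\infty^2$ by a factor of at most $2^{|I|}$. A permutation $\pi$ of $\Omega$ acts on vectors by $(\pi\x)(\pi z)=\x(z)$. We say that $\pi$ \emph{reads only $I$} if $\pi(z+v)=\pi(z)+v$ for every $v$ that vanishes on $I$.

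Following \cite{Ind}, we distribute the Euclidean mass evenly among short blocks and then embed each block. Known constructions suffice for the blocks.

\begin{Th}\label{known}
\emph{(a)} \cite{Rud,LLR} There is an explicit Euclidean isometry $J:\R^B\to\R^{B'}$ with $B'=B^{O(1)}$ and $\|J\y\|_1\ge\sqrt{B'/3}\,\|\y\|_2$.

\emph{(b)} \cite{Ind} There is an explicit embedding of $\ell_2^B$ into $\ell_1^{B'}$ with $B'=B^{1+o(1)}$ and distortion $1+o(1)$ as $B\to\infty$.
\end{Th}

We also use the lossless condenser of Guruswami, Umans and Vadhan, in the linear form observed by Cheraghchi.

\begin{Th}[\cite{GUV,Ch}]\label{guv}
Fix $\alpha\in(0,1)$. For integers $1\le k\le w$ and $\zeta\in(0,1/2)$, one can construct in time $(w/\zeta)^{O_\alpha(1)}$ linear maps $\Gamma_\sigma:\F_2^w\to\F_2^{w'}$, $\sigma\in\F_2^d$, with
\[
d=O_\alpha(\log(w/\zeta)),\qquad w'\le(1+\alpha)k+O_\alpha(\log(w/\zeta)),
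\]
such that $\E_\sigma|\Gamma_\sigma(S)|\ge(1-\zeta)|S|$ whenever $|S|\le2^k$.
\end{Th}

Fix $\eta\in(0,1/4)$. Let $Y\subset[w]$ have size $t\le w/2$, and suppose $w\ge C_\eta\log(w/\zeta)$. With $\alpha=\eta/2$ and $k=\lceil w-t-\eta w\rceil$ we have $w'\le w-t$. Choose an invertible linear map $\Lambda_\sigma$ that takes a $t$-dimensional subspace of $\ker\Gamma_\sigma$ onto $\F_2^Y$. Then
\begin{equation}\label{cond}
\E_\sigma\#\{Y\text{-fibers that meet }\Lambda_\sigma(S)\}\ge(1-\zeta)|S|
\qquad\text{if }|S|\le2^{w-t-\eta w}.
\end{equation}
We may increase $d$ by adding seed bits that are ignored.

The last tool is the small-bias generator of \cite{AGHP}. Define $\varphi:\F_{2^u}^2\to\F_2^a$ by $\varphi(\mu,\nu)_i=\operatorname{Tr}(\nu\mu^{i-1})$. For $0\ne c\in\F_2^a$ and a uniform input,
\begin{equation}\label{bias}
0\le\E(-1)^{c\cdot\varphi}=\PP\Big(\sum_ic_i\mu^{i-1}=0\Big)\le\lambda:=a2^{-u}.
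\end{equation}
Identify the domain of $\varphi$ with $\F_{2^{2u}}$, and let $\sigma$ range over $D$ distinct elements of this field. For $m\ge2$, define the \emph{shears}
\begin{equation}\label{shear}
(y,x)\longmapsto\big(y+\varphi(x_0+x_1\sigma+\dots+x_{m-1}\sigma^{m-1}),\,x\big),
\qquad y\in\F_2^a,\quad x\in\F_{2^{2u}}^m.
\end{equation}
We call $y$ the \emph{base point} and the $2um$ bits of $x$ the \emph{window}. A shear reads only its window. The idea of using a short block to take an expander step on the other bits comes from \cite{GW,RVW}.

\begin{Prop}\label{shears}
Let $A_\sigma\subset\F_2^a$ have densities $\delta_\sigma\le\delta$, with average $\bar\delta$. Let $Q(z)$ be the number of $\sigma$ for which the image of $z$ under the $\sigma$-th shear has its base point in $A_\sigma$. For uniform $z$,
\begin{align}
\PP(Q\ge2)&\le D^2(\delta^2+\lambda^2\delta),\label{sa}\\
\PP(Q\ge m)&\le(2D\delta)^m+D\lambda^2/\delta,\label{sb}\\
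\PP(Q/D-\bar\delta>2\nu)&\le\big(m/(\nu^2D)\big)^{m/2}+D\lambda^2/\nu^2
\qquad(\nu>0,\ m\text{ even}).\label{sc}
\end{align}
\end{Prop}

\begin{proof}
Given $y$, the $D$ events are $m$-wise independent, with probabilities $q_\sigma(y)=\PP(y+\varphi\in A_\sigma)$. By \eqref{bias} and Parseval's identity, $q_\sigma$ has mean $\delta_\sigma$ and variance at most $\lambda^2\delta_\sigma$. Hence $\E q_\sigma q_{\sigma'}\le\delta^2+\lambda^2\delta$, which gives \eqref{sa}.

By Chebyshev's inequality, all $q_\sigma(y)$ are at most $2\delta$ outside a set of $y$ of density $D\lambda^2/\delta$. A union bound over $m$-element sets of seeds gives \eqref{sb}.

Similarly, $q_\sigma(y)\le\delta_\sigma+\nu$ for all $\sigma$ outside a set of density $D\lambda^2/\nu^2$. Given $y$, the $m$-th central moment of $Q$ is the same as for independent events, so it is at most $(mD)^{m/2}$ by Hoeffding's inequality. Markov's inequality gives \eqref{sc}.
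\end{proof}

\section{Explicit uncertainty relations and embeddings}\label{s:main}

In this section we state the main result. Let $B\le N$ be a power of two, and split a unit vector $\y$ into $M=N/B$ consecutive blocks $\y_1,\dots,\y_M$. Put
\[
\tv_B(\y)=\frac12\sum_{b=1}^M\Big|\|\y_b\|_2^2-\frac1M\Big|\in[0,1].
\]

\begin{Th}[Uncertainty relations]\label{main}
There are absolute constants $C,c>0$ with the following property. Fix $\varepsilon\in(0,1/2)$ and $\gamma\in(0,1]$. For large $n$, there are explicit orthogonal $N\times N$ matrices $U_1,\dots,U_K$ and a block length $B\ge n$ such that
\begin{equation}\label{ur}
\frac1K\sum_{i=1}^K\tv_B(U_i\x)\le\tau\qquad\text{for every unit vector }\x,
\end{equation}
with either of the following sets of parameters:
\begin{itemize}
\item[(i)] $\tau=\varepsilon$, $\ K\le n^{C\log(1/\varepsilon)}$, and $B\le n^C$;
\item[(ii)] $\tau=1-c\gamma/\log(2/\gamma)$, $\ K\le n^\gamma$, and $B\le n^{C/\gamma}$.
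\end{itemize}
\end{Th}

Condition \eqref{ur} is the \emph{metric uncertainty relation} of \cite{FHS}. For fixed $\varepsilon$, that paper makes a constant fraction of the $n$ bits uniform with $K=n^{O(1)}$, or $n-O(\log^2n)$ bits uniform with $K=n^{O(\log n)}$. Part (i) gives $n-O(\log n)$ bits with $K=n^{O(1)}$. Their maps come with efficient quantum circuits, while we claim only running time polynomial in $N$.

The proof occupies Sections \ref{s:iso}--\ref{s:err}. We first derive the embeddings.

\begin{Cor}[Euclidean sections]\label{embed}
Fix $\varepsilon\in(0,1/2)$ and $\gamma\in(0,1]$. For every sufficiently large integer $N$ there are explicit linear maps $\Phi:\R^N\to\R^{N'}$ of the following two kinds:
\begin{itemize}
\item[(i)] $N'\le N(\log N)^{O(\log(1/\varepsilon))}$, and $\|\x\|_2\le\|\Phi\x\|_1\le(1+\varepsilon)\|\x\|_2$ for all $\x$;
\item[(ii)] $N'\le N(\log N)^\gamma$, the map $\Phi$ is a Euclidean isometry, and
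\[
\frac{\|\Phi\x\|_1}{\|\Phi\x\|_2}\ge\frac{c'\gamma}{\log(2/\gamma)}\sqrt{N'}\qquad(\x\ne0),
\]
where $c'>0$ is absolute.
\end{itemize}
\end{Cor}

\begin{proof}
Padding with zeros lets us assume $N=2^n$, at the cost of a factor $2$ in the redundancy. For a unit vector $\y$, the inequality $\sqrt{pq}\ge\min(p,q)$ and Cauchy--Schwarz give
\[
\sqrt M\,(1-\tv_B(\y))\le\sum_b\|\y_b\|_2\le\sqrt M.
\]
Suppose that $J:\R^B\to\R^{B'}$ satisfies $a\|\y\|_2\le\|J\y\|_1\le a'\|\y\|_2$. Put $\Phi\x=K^{-1/2}(J(U_i\x)_b)_{i,b}$. Then $N'=KMB'$ and
\begin{equation}\label{compose}
a(1-\tau)\sqrt{KM}\,\|\x\|_2\le\|\Phi\x\|_1\le a'\sqrt{KM}\,\|\x\|_2.
\end{equation}
If $J$ is a Euclidean isometry, so is $\Phi$.

For (i), use Theorem \ref{main}(i) with $\varepsilon/3$ and Theorem \ref{known}(b), and rescale.

For (ii), use Theorem \ref{main}(ii) with $\gamma/2$. To construct $J$, apply \eqref{compose} in dimension $B$, using Theorem \ref{main}(i) with $\varepsilon=1/4$ and Theorem \ref{known}(a). This gives an isometry with $B'=B(\log B)^{O(1)}$ and $a\ge\frac34\sqrt{B'/3}$. The total redundancy is at most $n^{\gamma/2+o(1)}$.
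\end{proof}

\begin{Rem}
Let $A$ be a matrix whose kernel is the range of the map in (ii). By \cite[Theorem 4.1]{XNTW}, $\ell_1/\ell_2$ minimization recovers every nonzero $s$-sparse vector from its image under $A$ when the ratio on the kernel exceeds $3\sqrt s$. The range is therefore an explicit real code of rate at least $(\log N)^{-\gamma}$ in which a constant fraction of errors can be corrected.
\end{Rem}

\section{An isolation criterion}\label{s:iso}

Call a subset of $\Omega$ \emph{$R$-isolated} if it meets each $R$-fiber at most once. If $\x$ has $R$-isolated support, then $|H_R\x|$ is constant on $R$-fibers. Under the squared mass of $H_R\x$, the bits in $R$ are then uniform and independent of the others. They can serve as the seed in \eqref{cond} without increasing the dimension. In this section we show that a constant number of permutations isolates most of any sparse set.

\begin{Th}[Isolation]\label{iso}
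Fix $A\ge1$ and $\varepsilon_0\in(0,1/2)$, and let $r$ be an integer with $\log n\le r\le A\log n$. There are sets $R\subset Z\subset[n]$, with $|R|=r$ and $|Z|=16r$, and explicit permutations $\pi_1,\dots,\pi_L$ that read only $Z$, with $L\le\varepsilon_0^{-C(A)}$, such that the following holds. Every $S\subset\Omega$ of density at most $2^{-12r}$ has subsets $S_1,\dots,S_L$ with
\[
\pi_s(S_s)\ \text{$R$-isolated for each $s$},\qquad \E_s|S_s|\ge(1-\varepsilon_0)|S|.
\]
\end{Th}

We apply the theorem to parts of a vector with bounded dynamic range. If $\|\x\|_2\le1$, a \emph{piece of height $\alpha$} is a restriction of $\x$ to a set $S$ on which $\alpha^2/2<\x(z)^2\le\alpha^2$. Then $\alpha^2|S|\le2$. Passing from $S$ to $S_s$ loses, on average, at most a fraction $2\varepsilon_0$ of the squared norm of the piece. Before proving the theorem, we record a first consequence.

\begin{Cor}[Coarse flattening]\label{coarse}
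Fix $\kappa\in(0,1)$ and $\varepsilon\in(0,1/2)$. There is an explicit list of at most $\varepsilon^{-C(\kappa)}$ orthogonal matrices $V$ such that $\E_V\dist(V\x,\mathcal Q(\kappa n))\le\varepsilon$ for all unit vectors $\x$.
\end{Cor}

\begin{proof}
Put $t=\lfloor\kappa n/4\rfloor$, $\eta=\kappa/5$ and $\zeta=n^{-4}$. Choose $r=O_\kappa(\log n)$ at least as large as $\log n$ and the seed length in \eqref{cond}. Apply Theorem \ref{iso}, and choose a set $Y$ of $t$ bits outside $R$. Let $\Pi$ apply $\Lambda_\sigma$ to the $w=n-r$ bits outside $R$, where $\sigma$ is read from $R$. We claim that for $4t\le g\le n$ and $\x\in\mathcal Q(g)$ with $\|\x\|_2\le1$,
\begin{equation}\label{onestep}
\E_s\dist\big(H_Y\Pi H_R\pi_s\x,\ \mathcal Q(g-t/2)\big)\le\sqrt{2\varepsilon_0}+o(1).
\end{equation}

The entries with square at most $2^{g-7t/4}/N$ have their image in $\mathcal Q(g-3t/4+r)$. Split the other entries into at most $n$ pieces, with heights $\alpha^2\le2^g/N$. Each support $S$ has size at most $2^{-9t/4}N$, so Theorem \ref{iso} applies. Restricting all pieces to their sets $S_s$ removes a vector of expected squared norm at most $2\varepsilon_0$.

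After $H_R\pi_s$, a restricted piece is supported on a set $\F_2^R\times S'$, where $|S'|\le|S|\le2^{w-t-\eta w}$. Its squared entries are at most $\alpha^2 2^{-r}$. After $\Pi$, keep one support point in each occupied $Y$-fiber. By \eqref{cond}, this removes squared norm at most $2\zeta$. The transform $H_Y$ maps what remains into $\mathcal Q(g-t)$. A sum of $n+1$ vectors in $\mathcal Q(g-3t/4+r)$ lies in $\mathcal Q(g-t/2)$, which proves \eqref{onestep}.

Start with $g=n$ and iterate with independent seeds, clipping after each step. After $O(1/\kappa)$ steps we have $g\le\kappa n$. The errors add, so it suffices to take $\varepsilon_0$ to be a small multiple of $\kappa^2\varepsilon^2$.
\end{proof}

\begin{Rem}
The entries of $V\x$ with square above $2^{2\kappa n}/N$ have norm at most $2\dist(V\x,\mathcal Q(\kappa n))$. The average Shannon entropy of $(V\x)^2$ is therefore at least $(1-2\varepsilon)(1-2\kappa)n$. This gives explicit strong entropic uncertainty relations with a number of bases independent of the dimension; see \cite{WW,FHS} for this question and for random constructions.
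\end{Rem}

The proof of Theorem \ref{iso} combines spectral steps with a small object found by exhaustive search, as in the lossless expanders of \cite{CRVW}.

\begin{proof}[Proof of Theorem \ref{iso}]
Let $\rho\in(0,1/2)$ be a constant chosen below, and put $D=\lceil1/\rho\rceil$.

\emph{Thinning.} Consider the shears with $m=2$, whose window has $4u$ bits. Let $S$ have density $\delta_0\le2^{-3u}$. Call a window fiber heavy if the sheared set has density above $2^{-u}$ in it. The heavy fibers have density at most $2^u\delta_0$. By \eqref{sa}, the fraction of points of $S$ that land in a heavy fiber for two or more seeds is at most $D^2(1+a^2)2^{-u}$. Discarding the heavy fibers thus loses on average at most the fraction
\begin{equation}\label{thin}
1/D+D^2(1+a^2)2^{-u}.
\end{equation}

\emph{The small object.} Put $u_0=\lfloor(\log n)/8\rfloor$, $v=\lfloor u_0/2\rfloor$ and $L_0=\lceil10/\rho\rceil$. Distinguish $v$ bits of $\F_2^{4u_0}$. We claim that there are $L_0$ permutations of this cube under which any set of $k\le2^{3u_0}$ points occupies, on average, at least $(1-\rho)k$ fibers in these bits.

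Choose the permutations at random and expose the images one at a time. Each image falls into an occupied fiber with conditional probability at most $2^{1-u_0/2}$. The probability that some set violates the claim is at most
\[
\sum_{k\ge1}2^{4u_0k}\,2^{L_0k}\,2^{(1-u_0/2)\rho L_0k}
\le\sum_{k\ge1}2^{(2L_0-u_0)k}<1.
\]
The cube has at most $\sqrt n$ points, so exhaustive search takes time $\exp(O_\rho(\sqrt n\log n))\le N$.

\emph{Composition.} First thin with $u=4r$, and let $Z$ be the window. By \eqref{thin}, the loss is at most $2\rho$. The remaining set has density at most $2^{-4r}$ in each $Z$-fiber.

Now perform the following move, in the same way in every $Z$-fiber. Thin with $u=u_0$, apply one of the $L_0$ permutations to the small window, and keep one point in each occupied fiber of the $v$ distinguished bits. Then set these $v$ bits aside, so that later moves neither read nor change them. Here $a\le16r$, so a move loses at most a fraction $3\rho$ on average. The retained points have distinct projections to the remaining bits, and the projection increases their density by at most $2^v$.

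Make $q=\lceil r/v\rceil=O(A)$ moves with independent seeds. Since $qv\le2r$, the density never exceeds $2^{-2r}\le2^{-3u_0}$, as thinning requires. Let $R$ consist of any $r$ of the bits set aside. The image of the retained points is $R$-isolated. With $\rho=\varepsilon_0/(3q+2)$, the total loss is at most $\varepsilon_0$, and $L=D^{q+1}L_0^q\le\varepsilon_0^{-C(A)}$.
\end{proof}

\section{A sufficient condition for flatness}\label{s:flat}

In this section we construct the main stages and prove that one successful isolation suffices. The numerical constants are not optimized.

Put $\eta=10^{-11}$ and $\zeta=n^{-610}$. Choose $d=O(\log n)$ such that $2^d\ge n/\zeta$ and $d$ seed bits suffice in \eqref{cond} for all $w\le n$. Put $r=2d$. For a fixed $\varepsilon_0\in(0,1/2)$, take $R,Z,\pi_1,\dots,\pi_L$ from Theorem \ref{iso}. Thus $L\le\varepsilon_0^{-C}$ with $C$ absolute. Define
\[
T_k=10^{-6}n\,(399/400)^{k-1},\qquad t_k=\lceil T_k/400\rceil+1.
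\]
Let $\ell$ be the last index with $t_\ell\ge A_0\log n$. The absolute constant $A_0$ is chosen so that, for $k\le\ell$,
\begin{equation}\label{large}
t_k\ge600(r+3)
\end{equation}
and \eqref{cond} is available with $w=2\cdot10^8t_k$. Then $\ell\to\infty$, $\ell\le300\log n$ and $T_{\ell+1}=O(\log n)$.

Choose disjoint sets $Y_1,\dots,Y_\ell$ outside $Z$ with $|Y_k|=t_k$. Extend each $Y_k$ to a set $X_k$ of $2\cdot10^8t_k$ bits, using bits outside $Z\cup\bigcup_iY_i$. There is room, since $|X_k|\le(1/2+o(1))n$ and different $X_k$ may overlap.

The permutation $\Pi_k$ reads two $d$-bit seeds $\sigma,\sigma'$ from $R$ and leaves them unchanged. It first applies the shear \eqref{shear} with seed $\sigma$, window $X_k$, $m=250000$ and $u=400t_k$. The base consists of all bits outside $R\cup X_k$. It then applies $\Lambda_{\sigma'}$ to $X_k$, with $Y=Y_k$. Thus $\Pi_k$ reads only $R\cup X_k$.

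For $s=(s_1,\dots,s_\ell)\in[L]^\ell$, stage $k$ is
\begin{equation}\label{stage}
O_k=W_{2k}W_{2k-1},\qquad
W_{2k-1}=H_RE_{2k-1}\pi_{s_k},\qquad
W_{2k}=H_{Y_k}E_{2k}\Pi_k,
\end{equation}
where the $E_h$ are diagonal sign matrices independent of $s$. Later stages translate the bits in $Y_k$, but never read them.

\begin{Th}[One isolation suffices]\label{flat}
There are explicit $E_1,\dots,E_{2\ell}$ and an absolute constant $C_0$ such that the following holds for every $s$ and every $j\le\ell$. Let $\va$ be supported on $S$, with
\[
\|\va\|_\infty\le\alpha,\qquad \alpha^2|S|\le2,\qquad
\alpha^2=2^g/N,\qquad 0.99T_j\le g\le T_j.
\]
If $\pi_{s_j}(S)$ is $R$-isolated, then
\[
O_\ell\cdots O_j\va=\mathbf f+\mathbf e,\qquad
\|\mathbf f\|_4^4\le n^{C_0}/N,\qquad \|\mathbf e\|_2\le n^{-3}.
\]
\end{Th}

We compare the squared entries with a nonnegative profile that evolves by averaging instead of by Hadamard transforms. The next proposition describes this profile.

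\begin{Prop}\label{profile}
Fix $k\le\ell$ and write $t=t_k$. Let $p\ge0$ be constant on $R$-fibers, with $\sum p\le2$ and $p\le P\le2^{400t}/N$. Let $p'$ be the average of $\Pi_kp$ on each $Y_k$-fiber. Then
\[
\sum_{z:\,p'(z)>P'}p'(z)\le6\zeta,\qquad
P':=2\max\{2^{-t}P,\ 2^{t/100}/N\}.
\]
\end{Prop}

\begin{proof}
Let $w=|X_k|$ and $a=n-r-w$. Write $p=2^{-r}f(y,x)$, with $y\in\F_2^a$ and $x\in\F_2^w$. Then $\sum f\le2$ and $f\le2^rP\le2^{400t-a-w}$. Let $f_\sigma$ be the sheared function. Put $\delta=2^{-t/300}$ and
\[
A_\sigma=\Big\{y:\sum_xf_\sigma(y,x)>2^{1-a}/\delta\Big\}.
\]
This set has density at most $\delta$. By \eqref{sb} and \eqref{large},
\[
\PP(Q\ge m)\le2^{-tm/600}+2^dn^22^{-800t}/\delta\le2^{1-401t}.
\]
The average mass of $f_\sigma$ over $A_\sigma$ equals $2^{-d}\sum fQ$. It is therefore at most $2^{1-t}+2m2^{-d}\le2\zeta$.

Fix $\sigma$ and $y\notin A_\sigma$. Put $k_0=\lfloor2^{w-t-t/300}\rfloor$ and $b=2^{r+t-1}P'$. The function $f_\sigma(y,\cdot)/b$ takes values in $[0,1]$ and has sum at most $k_0$. Hence it is a convex combination of indicators of sets of size at most $k_0$.

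Since $\eta w=t/500$, \eqref{cond} applies to these sets. After $\Lambda_{\sigma'}$, keep one point of each set in every $Y_k$-fiber that it meets. The retained part of $f_\sigma(y,\cdot)$ has all fiber sums at most $b$. The discarded part has, on average over $\sigma'$, at most a fraction $\zeta$ of the mass. A fiber with total mass above $2b$ loses at least half of it. Summing over $y$ and averaging over the seeds, such fibers carry mass at most $4\zeta$. On all other fibers over $y\notin A_\sigma$ we have $p'\le2^{1-r-t}b=P'$.
\end{proof}

To compare the vector with its profile, we expand the matrix products as sums over paths. Write $W_h=H_{I_h}E_h\varpi_h$, as in \eqref{stage}. Fix $s$ and $j$. For $h\ge2j-1$, let $G_h$ be the group of $v\in\Omega$ supported on $Y_j\cup\dots\cup Y_{\lfloor h/2\rfloor}$; in particular $G_{2j-1}=\{0\}$. By construction,
\begin{equation}\label{cov}
\varpi_{h+1}(z+v)=\varpi_{h+1}(z)+v
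\quad\text{and}\quad v|_{I_{h+1}}=0\qquad(v\in G_h).
\end{equation}

A \emph{path} up to time $h$ is a sequence $\xi=(z_{2j-1},\dots,z_h)$ with $z_i\in\varpi_i(z_{i-1})+\F_2^{I_i}$. Its sign is $\sgn\xi=\prod_{i=2j}^h\sgn W_i(z_i,z_{i-1})$. For $v\in G_h$, let $\xi+v$ be obtained by adding to each $z_i$ the coordinate projection of $v$ onto $G_i$. By \eqref{cov}, the map $\xi\mapsto\xi+v$ is a bijection from the paths ending at $z$ to those ending at $z+v$. It \emph{preserves the starting point}. For this reason, the signs can be chosen without knowing $\va$.

\begin{Prop}\label{signs}
There are explicit $E_1,\dots,E_{2\ell}$ with the following property for all $s$, $j$ and $2j\le h<2\ell$. Let $\xi_1,\dots,\xi_4$ be paths up to time $h$, with endpoints $z^1,\dots,z^4$. If some endpoint occurs an odd number of times, then
\begin{equation}\label{sign}
\Big|\E_{v\in G_h}\prod_{i=1}^4\sgn(\xi_i+v)\,
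E_{h+1}\big(\varpi_{h+1}(z^i)+v\big)\Big|\le|G_h|^{-1/4}.
\end{equation}
\end{Prop}

\begin{proof}
Take $E_1=E_2=I$ and choose the other matrices in order. For fixed $s,j,h$ there are at most $N^2$ paths, since $\sum_i|I_i|\le n$. Thus $E_{h+1}$ is subject to at most $\ell L^\ell N^8\le N^9$ conditions.

Fix one condition. Denote the average in \eqref{sign} by $F$, and write $G=G_h$, so that $n^8\le|G|\le N$. Each term of $F$ is a fixed sign times a product of two or four distinct entries of $E_{h+1}$. At most $4|G|$ entries occur, each in at most four terms. For independent uniform signs, $\E F=0$, and the bounded differences inequality gives
\[
\PP(|F|>|G|^{-3/8})\le2\exp(-|G|^{1/4}/128)\le2e^{-n^2/128}.
\]

Let $q$ be the least even integer with $|G|^q\ge N^{88}$. Then $|G|^q\le N^{90}$. Now draw the $N$ signs from the generator \eqref{bias} with $a=N$ and $u=35n$. Since $F^q$ is an average of signed parities, its expectation changes by at most $N^{-34}$. Markov's inequality gives
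\[
\PP(|F|>|G|^{-1/4})\le|G|^{-q/8}+N^{23}\big(2e^{-n^2/128}+N^{-34}\big)\le3N^{-11}.
\]
So one of the $N^{70}$ outputs of the generator satisfies every condition. We find it by checking them all.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Put $\psi_{2j-1}=W_{2j-1}\va$. Let $S'$ be the union of the $R$-fibers that meet $\pi_{s_j}(S)$, and put $p_{2j-1}=\alpha^22^{-r}\mathbf 1_{S'}$. Isolation gives $\psi_{2j-1}^2\le p_{2j-1}$ and $\sum p_{2j-1}\le2$. Define
\[
P_{j-1}=\alpha^22^{-r},\qquad
P_k=2\max\{2^{-t_k}P_{k-1},\ 2^{t_k/100}/N\}\quad(k\ge j).
\]
By induction, $P_k\le2^{T_{k+1}}/N$.

For $h\ge2j$, obtain $\psi_h$ by applying $W_h$ to $\psi_{h-1}$, and obtain $p_h$ by averaging $\varpi_hp_{h-1}$ on $I_h$-fibers. At an even time $h=2k$, we then set both functions to zero on the set $\mathcal D_k$ where the profile exceeds $P_k$. Since $p_{2k-1}$ is constant on $R$-fibers and at most $P_{k-1}\le2^{400t_k}/N$, Proposition \ref{profile} shows that this removes profile mass at most $6\zeta$.

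\emph{Path expansion.} A path survives if it starts in $S'$ and avoids $\mathcal D_k$ at each time $2k$. Let $\mu_h(z)$ count the surviving paths that end at $z$ at time $h$. Put $\omega_h^2=\alpha^2\prod_{i=2j-1}^h2^{-|I_i|}$. Then
\begin{equation}\label{count}
p_h=\omega_h^2\mu_h.
\end{equation}
The bijection $\xi\mapsto\xi+v$ shows, by induction on time, that $\mathcal D_k$ is $G_{2k}$-invariant, that translation preserves survival, and that $p_h$ is $G_h$-invariant. As translation also preserves the starting point,
\begin{equation}\label{expand}
\psi_h(z+v)=\sum_\xi c_\xi\sgn(\xi+v)\qquad(v\in G_h).
\end{equation}
The sum runs over the $\mu_h(z)$ surviving paths to $z$. The coefficients do not depend on $v$, and $|c_\xi|\le\omega_h$.

\emph{The number of paths.} Put $e_k=\log(P_k/\omega_{2k}^2)$ and $\Sigma_k=t_j+\dots+t_k$. Since $g\ge0.99T_j$, we have $e_j=1$. For $k>j$,
\[
e_k=1+\max\big\{e_{k-1}+r,\ \ t_k/100+(k-j+1)r+\Sigma_k-g\big\}.
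\]
Also $\Sigma_k\le T_j+2(k-j+1)$, so $\Sigma_k-g\le\Sigma_k/100+2(k-j+1)$. Using \eqref{large} and $2/100+1/600<1/40$, we obtain $e_k\le\Sigma_k/40$ by induction.

If $k>j$ and $h+1\in\{2k-1,2k\}$, then $|G_h|=2^{\Sigma_{k-1}}$ and $\Sigma_k\le2\Sigma_{k-1}$. Consequently,
\begin{equation}\label{few}
\mu_{h+1}\le2^{e_k}\le|G_h|^{1/8}.
\end{equation}

\emph{Fourth moments.} We claim that for all $z$ and $h\ge2j-1$,
\begin{equation}\label{fourth}
\E_{v\in G_h}\psi_h(z+v)^4\le4^{h-2j+1}p_h(z)^2.
\end{equation}
This is known at $h=2j-1$. At $h=2j$ it follows from \eqref{count}, \eqref{expand} and $\mu_{2j}\le2$.

Assume it holds at some $h\ge2j$, and let $z$ be a point that is not removed at time $h+1$. Write $I=I_{h+1}$ and $\varpi=\varpi_{h+1}$. By \eqref{cov}, for $v\in G_h$,
\[
\psi_{h+1}(z+v)=2^{-|I|/2}\sum_{z':\,\varpi z'\in z+\F_2^I}
\pm E_{h+1}(\varpi z'+v)\,\psi_h(z'+v),
\]
where the signs $\pm$ do not depend on $v$. Take the fourth power and average over $v$.

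By Cauchy--Schwarz and \eqref{fourth}, the terms in which the four points $z'$ are equal in pairs contribute at most
\[
3\cdot4^{h-2j+1}\Big(2^{-|I|}\sum_{z'}p_h(z')\Big)^2=3\cdot4^{h-2j+1}p_{h+1}(z)^2.
\]
In the other terms, substitute \eqref{expand} and apply \eqref{sign}. Their total is at most
\[
|G_h|^{-1/4}\big(\omega_{h+1}\mu_{h+1}(z)\big)^4
=|G_h|^{-1/4}\mu_{h+1}(z)^2p_{h+1}(z)^2\le p_{h+1}(z)^2,
\]
by \eqref{few}. This gives the required bound for the average over $G_h$. Since $p_{h+1}$ and the removed set are $G_{h+1}$-invariant, the bound also holds for the average over $G_{h+1}$. On removed cosets both sides vanish. This proves \eqref{fourth}.

\emph{Conclusion.} Take $\mathbf f=\psi_{2\ell}$. By \eqref{fourth},
\[
\|\mathbf f\|_4^4\le4^{2\ell}\cdot2P_\ell\le n^{C_0}/N.
\]
The set $\mathcal D_k$ is a union of $Y_k$-fibers, and $\Pi_k^{-1}\mathcal D_k$ is $G_{2k-1}$-invariant. So the vector removed at time $2k$ has squared norm
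\[
\sum_{z\in\Pi_k^{-1}\mathcal D_k}\psi_{2k-1}(z)^2
\le4^\ell\sum_{z\in\Pi_k^{-1}\mathcal D_k}p_{2k-1}(z)\le6\cdot4^\ell\zeta,
\]
again by \eqref{fourth}. The later maps are orthogonal, so $\|\mathbf e\|_2\le\ell\,2^\ell\sqrt{6\zeta}\le n^{-3}$.
\end{proof}

\section{Error analysis}\label{s:err}

In this section we pass from a single piece to a general vector. Fix $\theta\in(0,1]$. Choose the seeds $s_k$ independently: with probability $\theta$ let $s_k$ be uniform on $[L]$, and otherwise let $s_k=1$. Put
\[
\beta=\theta(1-2\varepsilon_0),\qquad O=O_\ell\cdots O_1.
\]

\begin{Th}[Errors do not accumulate]\label{err}
Let $\mathcal K=\{\mathbf f:\|\mathbf f\|_4^4\le n^{C_1}/N\}$, with $C_1$ a sufficiently large absolute constant. If $\x\in\mathcal Q(T_1)$ and $\|\x\|_2\le1$, then
\[
\E\dist(O\x,\mathcal K)\le\sqrt{1-\beta}+o(1).
\]
\end{Th}

The reason is that one stage changes the magnitudes of entries by a limited factor. Before an entry can become too large, it must pass through the range covered by Theorem \ref{flat}. There, a fraction $\beta$ of the mass is removed for good. We first show that this estimate implies the main theorem.

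\begin{proof}[Proof of Theorem \ref{main}]
Choose $V$ from Corollary \ref{coarse}, with $\kappa=10^{-6}$ and error $\varepsilon_0$, independently of $s$. For a unit vector $\x$, put $\y=OV\x$. Applying Theorem \ref{err} to the clipped version of $V\x$ gives
\[
\E\dist(\y,\mathcal K)\le\sqrt{1-\beta}+\varepsilon_0+o(1).
\]
Put $C_2=C_1+4$ and write $\y=\y'+\y''$, where $\y''$ contains the entries with square above $n^{C_2}/N$. There are at most $Nn^{-C_2}$ such entries. By H\"older's inequality, every vector of $\mathcal K$ has norm at most $1/n$ on them. Hence
\[
\|\y''\|_2^2\le\|\y''\|_2\le\dist(\y,\mathcal K)+1/n.
\]

Apply one more independent random shear, with its window on the last bits. Take $D=\lceil n^{\gamma/4}\rceil$ and $u=\lceil(C_2+2)\log n\rceil$, and let $m$ be the least even integer that is at least $16(C_2+1)/\gamma$. The window fibers are our blocks, so $B=2^{2um}$ and $n\le B\le n^{C/\gamma}$.

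Fix $\y$. Let $q_\sigma(b)$ be the squared mass of the sheared $\y'$ in block $b$, and let $A_\sigma=\{b:q_\sigma(b)>\|\y'\|_2^2/M\}$. With $\nu=n^{-\gamma/16}$, the right side of \eqref{sc} is $O_\gamma(n^{-C_2-1})$. Therefore
\[
\E_\sigma\frac12\sum_b\Big|q_\sigma(b)-\frac{\|\y'\|_2^2}{M}\Big|
=\sum_z\y'(z)^2\Big(\frac{Q(z)}D-\bar\delta\Big)\le2\nu+O_\gamma(1/n).
\]
Restoring $\y''$ adds at most $\|\y''\|_2^2$ to the total variation distance. If $U$ denotes $OV$ followed by this shear, then
\begin{equation}\label{final}
\E\tv_B(U\x)\le\sqrt{1-\theta(1-2\varepsilon_0)}+\varepsilon_0+o(1).
\end{equation}

For (i), take $\theta=\gamma=1$ and $\varepsilon_0=\varepsilon^2/18$. The right side of \eqref{final} is then at most $\varepsilon$. The matrix $U$ is uniform on a list of length $\varepsilon_0^{-O(1)}L^\ell D\le n^{C\log(1/\varepsilon)}$.

For (ii), take a rational $\theta$ between $c_1\gamma/\log(2/\gamma)$ and twice this number, with $c_1$ small, and put $\varepsilon_0=\theta/8$. The right side of \eqref{final} is at most $1-\theta/4+o(1)$. With probability $1-o(1)$, at most $2\theta\ell$ of the seeds differ from $1$. The number of such seed sequences is at most
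\[
\big(eL/(2\theta)\big)^{2\theta\ell}\le n^{O(\theta\log(1/\theta))}\le n^{\gamma/4}.
\]
Including $V$ and the last shear, there are at most $n^{\gamma/2+o(1)}$ such outcomes. Put $K=\lfloor n^\gamma\rfloor$. List each of these outcomes $\lfloor Kp\rfloor$ times, where $p$ is its probability, and fill the remaining places with identity matrices. The uniform distribution on this list is within $o(1)$ in total variation of the law of $U$. Since $0\le\tv_B\le1$, \eqref{ur} holds with $\tau=1-\theta/5$.
\end{proof}

It remains to prove Theorem \ref{err}.

\begin{proof}[Proof of Theorem \ref{err}]
Put $\x_1=\x$. We define vectors $\x_k$ of norm at most $1$ that depend only on $s_1,\dots,s_{k-1}$. Split $\x_k=\vb_k+\va_k+\vc_k$ according to whether $N\x_k(z)^2$ lies in
\[
(2^{T_k},\infty),\qquad(2^{0.99T_k},2^{T_k}],\qquad\text{or}\qquad[0,2^{0.99T_k}].
\]
Note that $\vb_1=0$. Split $\va_k$ into at most $n$ pieces, with heights as in Theorem \ref{flat}. Their supports $S$ have density at most $2^{-0.99T_k}\le2^{-12r}$ and do not depend on $s_k$. Let $\va_k^+$ be the sum of the restrictions of the pieces to the sets $S_{s_k}$ of Theorem \ref{iso}, and let $\va_k^-=\va_k-\va_k^+$. Then
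\begin{equation}\label{absorb}
\E\|\va_k^+\|_2^2\ge\beta\,\E\|\va_k\|_2^2.
\end{equation}
Define $\x_{k+1}=O_k(\x_k-\va_k^+)$. Since $\va_k^+$ is a restriction of $\x_k$,
\begin{equation}\label{energy}
\|\x_{k+1}\|_2^2=\|\x_k\|_2^2-\|\va_k^+\|_2^2.
\end{equation}

By \eqref{large},
\[
\|O_k\vc_k\|_\infty^2\le2^{0.99T_k+r+t_k}/N\le n^{-2}\,2^{T_{k+1}}/N.
\]
On the support of $\vb_{k+1}$ we therefore have $|O_k(\vb_k+\va_k^-)|\ge(1-1/n)|\vb_{k+1}|$. The vectors $\vb_k$ and $\va_k^-$ have disjoint supports, so
\begin{equation}\label{flux}
(1-1/n)^2\|\vb_{k+1}\|_2^2\le\|\vb_k\|_2^2+\|\va_k^-\|_2^2.
\end{equation}

Put $A^\pm=\sum_{k\le\ell}\E\|\va_k^\pm\|_2^2$ and $\Delta=\E\|\vb_{\ell+1}\|_2^2$. Since $\ell=o(n)$, relations \eqref{absorb}, \eqref{energy} and \eqref{flux} give, respectively,
\[
\beta A^-\le(1-\beta)A^+,\qquad\Delta\le1-A^+,\qquad(1-o(1))\Delta\le A^-.
\]
It follows that
\[
(1-o(1))\Delta\le\beta A^-+(1-\beta)(1-A^+)\le1-\beta.
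\]

Finally,
\[
O\x=\vb_{\ell+1}+(\x_{\ell+1}-\vb_{\ell+1})+\sum_{k=1}^\ell O_\ell\cdots O_k\va_k^+.
\]
The second term satisfies $\|\x_{\ell+1}-\vb_{\ell+1}\|_4^4\le2^{T_{\ell+1}}/N=n^{O(1)}/N$. The sum involves at most $n\ell$ restricted pieces, and Theorem \ref{flat} applies to each of them. By the triangle inequalities in $\ell_4$ and $\ell_2$,
\[
\dist(O\x,\mathcal K)\le\|\vb_{\ell+1}\|_2+\ell n^{-2}
\]
for a suitable absolute $C_1$. Taking expectations completes the proof.
\end{proof}

\section{Conclusion and future work}\label{s:end}

We have constructed explicit almost isometric embeddings of $\ell_2^N$ into $\ell_1$ with polylogarithmic redundancy, and explicit sections of constant distortion with redundancy $(\log N)^\gamma$ (Corollary \ref{embed}). Theorem \ref{iso} obtains long seeds from the sparsity of the vector itself. Theorem \ref{flat} protects a successfully treated piece against all later stages, and Theorem \ref{err} makes the total error independent of the number of stages.

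The results are asymptotic, and the constants and the exponent of the running time are very large. Constant distortion with constant redundancy remains open. Our method uses fresh choices at a constant proportion of its stages, so it does not reach that goal. It would also be interesting to obtain redundancy polynomial in both $\log N$ and $1/\varepsilon$, and to replace the two exhaustive searches by constructions that run in time polynomial in $\log N$.

\end{document}
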